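\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\mc}{\mathcal}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\HZ}{\mathrm{H}\mathbb{Z}}
\newcommand{\MZ}{\mathrm{M}\mathbb{Z}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Mor}{\mathrm{Mor}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Cylinder homomorphisms and complex bordism]{Cylinder homomorphisms and complex bordism for rationally connected varieties}
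\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every smooth projective rationally connected complex variety, we determine the subgroup of the integral homology that is swept out by families of one-cycles over smooth projective bases. It is described by complex bordism and depends only on the homotopy type.

The quotient by this subgroup is a stable birational invariant introduced by Voisin. We show that it vanishes when the homology is torsion free, so that the middle cohomology then has strong coniveau at least one. This covers all smooth Fano complete intersections. We also construct, for each prime $p$, a unirational variety for which the invariant has order divisible by $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
All varieties are defined over $\CC$. Homology and cohomology refer to the space of complex points, with integral coefficients unless others are displayed. A rationally connected variety is always smooth and projective; in particular it is simply connected. A finite complex is a finite CW complex. We write $\MU$ for the complex bordism spectrum and $\HZ$ for the integral Eilenberg--Mac Lane spectrum.

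\subsection{The cylinder filtration}
When a curve in a variety moves along a topological cycle of its parameter space, it sweeps out a homology class. A rationally connected variety contains so many curves that one may hope to obtain all of its homology in this way.

\begin{defn}[{\cite[Definition 1.1]{Voi}}]
Let $X$ be a smooth projective variety and let $k\geq 2$. The group $\Cyl_k(X)\subset H_k(X)$ is generated by the images of the cylinder homomorphisms
\[
\Gamma_*: H_{k-2}(W)\to H_k(X),
\]
where $W$ is a \emph{smooth} projective variety and $\Gamma\in \CH_{\dim W+1}(W\times X)$. We put
\[
I_k(X)=H_k(X)/\Cyl_k(X).
\]
\end{defn}

The subgroup $\Cyl_k(X)$ is denoted by $\widetilde N_{1,\mathrm{cyl}}H_k(X,\ZZ)$ in \cite{Voi}. Voisin proved that $I_k(X)$ is a stable birational invariant, that it vanishes if $X$ has a cohomological decomposition of the diagonal, and that it is finite if $X$ is rationally connected \cite[Propositions 1.4, 1.5, 1.10]{Voi}. Her work leaves the following problem.

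\begin{ques}\label{q:main}
Let $X$ be rationally connected. Is $I_k(X)=0$ for all $k\geq 2$? If not, what is this group?
\end{ques}

The case $k=2$ is the integral Hodge conjecture for one-cycles, and the case $k=3$ is the subject of \cite{Voi}. In these two cases the vanishing is now known \cite{IHC,HW1,TX}. Our answer in general involves the following topological notion.

Let $K$ and $X$ be CW complexes. A stable map $\gamma:K_+\wedge S^r\to \MU\wedge X_+$ induces homomorphisms $\gamma_*:H_j(K)\to H_{j+r}(X)$, by smashing with $\HZ$ and applying the orientation $\HZ\wedge\MU\to\HZ$.

\begin{defn}
The group $\Cyl^{\MU}_k(X)\subset H_k(X)$ consists of the classes $\gamma_*w$, where $K$ is a finite complex, $\gamma:K_+\wedge S^2\to\MU\wedge X_+$ is a stable map, and $w\in H_{k-2}(K)$.
\end{defn}

If $K$ is a manifold, then $\gamma$ is represented by a proper complex oriented map $\pi:M\to K$ of relative real dimension two and a continuous map $f:M\to X$, and $\gamma_*=f_*\pi^!$. Our main theorem is proved in Section \ref{sec:proof}.

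\begin{thm}\label{thm:main}
Let $X$ be a rationally connected variety. Then for all $k\geq2$,
\[
\Cyl_k(X)=\Cyl_k^{\MU}(X).
\]
In particular, $I_k(X)$ depends only on the homotopy type of $X$.
\end{thm}

\begin{cor}\label{cor:main}
Let $X$ be a rationally connected variety and let $k\geq 2$.
\begin{enumerate}
\item The image of $\MU_k(X)\to H_k(X)$ is contained in $\Cyl_k(X)$.
\item Let $p$ be a prime. If $H_j(X)$ has no $p$-torsion for $j\leq k-2p+1$, then $I_k(X)$ has order prime to $p$.
\item We have $I_k(X)=0$ for $k\leq 4$. For $k=5,6$, the group $I_k(X)$ is isomorphic to the image of the differential $d_3:H_k(X)\to H_{k-3}(X)$ of the Atiyah--Hirzebruch spectral sequence for $\MU$.
\end{enumerate}
\end{cor}

The first part of Question \ref{q:main} has a negative answer. For each prime, this happens in the first degree that Corollary \ref{cor:main} allows. The examples are constructed in Section \ref{sec:examples}.

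\begin{thm}\label{thm:example}
For every prime $p$ and every $i\geq1$, there is a unirational smooth projective variety $X$ such that $I_{2p^i+1}(X)$ surjects onto $\ZZ/p$.
\end{thm}

\subsection{The strong coniveau filtration}
Let $d=\dim X$. Following Benoist and Ottem \cite{BO}, a cohomology class of $X$ has \emph{strong coniveau at least $c$} if it is the Gysin image of a class on a smooth projective, possibly disconnected, scheme of pure dimension $d-c$.

\begin{thm}\label{thm:coniveau}
Let $X$ be a rationally connected variety of dimension $d$, and let $2\leq k\leq d$. If $H_j(X)$ is torsion free for $j\leq k-3$, then every class in $H^{2d-k}(X)$ has strong coniveau at least $d-k+1$.

In particular, if $X$ is a smooth Fano complete intersection of ample divisors in a rational homogeneous space, then $I_k(X)=0$ for all $k\geq 2$, and $H^d(X)$ has strong coniveau at least $1$.
\end{thm}

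For Fano complete intersections in projective space, Voisin proved the last assertion when $d=3$, and when the scheme of lines has the expected dimension and its singular locus has codimension at least $d-2$ \cite[Theorem 1.13]{Voi}.

\subsection{Method of proof}
The inclusion $\Cyl_k\subset\Cyl_k^{\MU}$ follows from resolution of singularities. The other inclusion is proved in two steps.

The first step treats families of spheres in a rationally connected variety $Y$. We make a continuous family of based maps $S^2\to Y$ holomorphic by gluing in many very free rational curves. The curves that are needed change with the parameter. If they were created and destroyed as the parameter varies, we would only obtain a family of cycles over a singular space. We therefore keep all of them attached at all times, and slide the unused ones along the sphere to a region where the map is constant. The whole family then lies in the smooth locus of one parameter space, and a compactification of this locus is the required base (Theorem \ref{thm:spheres}).

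The second step turns bordism classes into families of spheres. We take for $Y$ a compactification of the scheme of finite local complete intersections with a map to $X$. This variety is again rationally connected, and it carries a family of zero-cycles on $X$. Using a theorem of Elmanto, Hoyois, Khan, Sosnilo and Yakerson \cite{EHKSY}, we show that these schemes approximate the infinite loop space of $\MU\wedge X_+$. This gives Theorem \ref{thm:hilb}, and the first step applied to $Y$ finishes the proof.

\subsection{Related work}
\subsubsection{One-cycles on rationally connected varieties}
Voisin proved that $H_3(X)$ modulo torsion is generated by cylinders when $X$ is a rationally connected threefold \cite{Voi}. Tian \cite{Tia}, using his work with Koll\'ar \cite{KT}, showed in every dimension that a class in $H_3(X)$ supported on a surface lies in $\Cyl_3(X)$. The device of attaching very free curves to bring a family of nodal curves into the smooth locus of its parameter space appears in these papers. Tian and Xu proved that $I_2(X)=I_3(X)=0$, together with $\ell$-adic versions in all characteristics \cite{TX}. Over $\CC$, the case $k=2$ is also proved in \cite{IHC,HW1}.

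Hu and Wu prove that the cycle map from the Lawson homology of one-cycles to $H_k(X)$ is an isomorphism for all $k\geq2$ \cite{HW2}. Thus all classes are swept out by families over Chow varieties, which are singular in general. We do not use their theorem. Theorem \ref{thm:example} shows that these parameter spaces cannot always be replaced by smooth ones, and Theorem \ref{thm:main} says exactly when they can.

\subsubsection{Gluing rational curves}
The idea of cancelling the error in a non-linear Cauchy--Riemann equation by inserting many small bubbles goes back to Taubes and Donaldson in gauge theory \cite{Tau,Don}, and to Donaldson and Gournay for maps of Riemann surfaces \cite{Don,Gou}. Parametric versions for rationally connected targets are developed in \cite{HW1,HW2}; see also \cite{Sph}. We give a complete proof of the version that we need.

\subsubsection{Topological obstructions}
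Benoist and Ottem \cite{BO} used Steenrod operations and complex cobordism to obstruct strong coniveau, following the method of Atiyah--Hirzebruch and Totaro for the integral Hodge conjecture. Ottem and Rennemo \cite{OR} found Fano varieties on which that obstruction is non-zero. Lemma \ref{lem:milnor} is the analogous obstruction for cylinders.

\subsection{Structure of the paper}
Section \ref{sec:pre} collects preliminary facts. Sections \ref{sec:spheres} and \ref{sec:hilb} contain the two steps described above, and are independent of each other. They are combined in Section \ref{sec:proof}. Section \ref{sec:examples} contains the examples, and Section \ref{sec:questions} records what remains open. The results depend on each other as follows.
\[
\xymatrix@R=1em@C=1.6em{
\text{Theorem \ref{thm:spheres}}\ar[r] & \text{Theorem \ref{thm:main}}\ar[r] & \text{Corollary \ref{cor:main}}\ar[r] & \text{Theorem \ref{thm:coniveau}}\\
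\text{Theorem \ref{thm:hilb}}\ar[ur] & & \text{Lemma \ref{lem:milnor}}\ar[r] & \text{Theorem \ref{thm:example}}
}
\]

\section{Preliminaries}\label{sec:pre}
\subsection{Algebraic and topological cylinders}

\begin{lem}\label{lem:basic}
Let $X$ and $Y$ be smooth projective varieties and let $k\geq 2$.
\begin{enumerate}
\item We have $\Cyl_k(X)\subset \Cyl_k^{\MU}(X)$.
\item If $Z\in\CH^{\dim X}(Y\times X)$, then $Z_*\Cyl_k(Y)\subset\Cyl_k(X)$.
\item The image of $\MU_k(X)\to H_k(X)$ is contained in $\Cyl^{\MU}_k(X)$, with equality for $k\leq 6$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We may assume that $\Gamma\subset W\times X$ is a subvariety. Choose a resolution of $\Gamma$, and let $\pi$ and $f$ be its maps to $W$ and $X$. Then $\pi$ is proper and complex oriented of relative real dimension two, and $\Gamma_*=f_*\pi^!$. The Pontryagin--Thom construction gives the stable map.

(2) We have $Z_*\Gamma_*=(Z\circ\Gamma)_*$ and $Z\circ\Gamma\in\CH_{\dim W+1}(W\times X)$.

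(3) For the inclusion, take $K=S^{k-2}$ and compose with the collapse $K_+\wedge S^2\to S^k$. For the equality, recall that every homology class of degree at most $4$ is represented by a closed oriented manifold, and that oriented manifolds of these dimensions have stable complex structures. So if $k\leq6$, then $w$ lifts to $\MU_{k-2}(K)$, and $\gamma_*w$ lifts to $\MU_k(X)$.
\end{proof}

\subsection{Combs and their smoothings}\label{sec:combs}
Let $S$ be the smooth variety of tuples $(z_\nu,\epsilon_\nu)_{1\leq\nu\leq N}\in\CC^{2N}$ with distinct $z_\nu$. Define $\mc C\subset S\times\PP^1\times(\PP^1)^N$ by the homogenized equations
\[
(z-z_\nu)\,w_\nu=\epsilon_\nu,\qquad 1\leq \nu\leq N.
\]
Then $\mc C\to S$ is a flat projective family of nodal curves of genus $0$. A fiber consists of a \emph{handle}, which maps isomorphically to the $z$-line, and of one \emph{tooth} $\{z=z_\nu\}$ for each $\nu$ with $\epsilon_\nu=0$. The tooth has coordinate $w_\nu$ and meets the handle at $w_\nu=0$.

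Let $Y$ be a smooth projective variety, and put $\mc M=\Mor_S(\mc C,Y\times S)$. Let $K$ be a connected finite complex. A \emph{continuous family} over $K$ consists of a continuous map $K\to S$ and a continuous map $F:\mc C_K\to Y$, where $\pi:\mc C_K\to K$ is the pull-back of $\mc C$. The Leray spectral sequence and the trace map define integration along the fibers,
\[
\textstyle\int: H^{j+2}(\mc C_K,\QQ/\ZZ)\to H^j(K,R^2\pi_*\QQ/\ZZ)\to H^j(K,\QQ/\ZZ).
\]
It commutes with base change. Given $w\in H_j(K)$, we say that $(F,w)$ \emph{sweeps} the class $\beta\in H_{j+2}(Y)$ if
\[
\textstyle\langle x,\beta\rangle=\langle\int F^*x,w\rangle\quad\text{for all }x\in H^{j+2}(Y,\QQ/\ZZ).
\]
There is at most one such $\beta$. The condition is unchanged by a homotopy of continuous families.

\begin{lem}\label{lem:smoothlocus}
Assume that for every $q\in K$, the restriction $F_q$ of $F$ to the fiber over $q$ is holomorphic and is a smooth point of $\mc M$. Then $(F,w)$ sweeps a class in $\Cyl_{j+2}(Y)$.
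\end{lem}
\begin{proof}
We first check that the map $\phi:K\to\mc M$, $q\mapsto F_q$, is continuous. The graphs of the $F_q$ are reduced curves of arithmetic genus $0$ and constant degree in $(\PP^1)^{N+1}\times Y$. If $q_n\to q$, every accumulation point of the graphs of the $F_{q_n}$ in the Hilbert scheme contains the graph of $F_q$. It has the same Hilbert polynomial, so it equals that graph.

Thus $\phi(K)$ lies in a connected component $W^0$ of the smooth locus of $\mc M$, which is a smooth quasi-projective variety. Let $W$ be a smooth projective compactification. Push the fundamental cycle of $\mc C_{W^0}$ forward to $W^0\times Y$, and let $\Gamma$ be its closure in $W\times Y$. Over the smooth base $W^0$, integration along the fibers is the Gysin map. Hence $\phi^*\Gamma^*x=\int F^*x$, and $(F,w)$ sweeps $\Gamma_*\phi_*w$.
\end{proof}

\subsection{Moving very free curves}

\begin{lem}\label{lem:exp}
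Let $e:A\to Y$ be a smooth morphism of smooth quasi-projective varieties.
\begin{enumerate}
\item There are holomorphic maps $\exp_x:(T_xY,0)\to (Y,x)$, depending smoothly on $x\in Y$, whose derivative at $0$ is the identity.
\item There is a continuous map $(a,x)\mapsto\rho(a,x)\in A$, defined on a neighbourhood of the graph of $e$ and holomorphic in $x$, with $e(\rho(a,x))=x$ and $\rho(a,e(a))=a$.
\end{enumerate}
\end{lem}
\begin{proof}
Embed $Y$ in a projective space. The complement of the hyperplane $x^\perp$ is a Hermitian vector space with origin $x$. The orthogonal projection from $Y$ to $T_xY$ is invertible near $x$, and $\exp_x$ is its inverse.

For (2), choose a smooth complex subbundle of $T_A$ complementary to $\ker(de)$. On its fiber at $a$, the map $e\circ\exp_a$ is invertible near $0$. Let $\rho(a,\cdot)$ be this inverse followed by $\exp_a$.
\end{proof}

Now let $Y$ be rationally connected of dimension $n\geq 1$. By \cite[Proposition 3.2]{TX}, there is an irreducible family $A_0$ of very free maps $a:\PP^1\to Y$ such that the evaluation $e(a)=a(0)$ is smooth and surjective, with geometrically integral generic fiber. Choose a proper Zariski closed subset $B\subset Y$ outside which the fibers of $A_0\to Y$ are connected. Let $A$ be the component of the scheme of all very free maps that contains $A_0$. It is smooth and quasi-projective. Since $H^1(\PP^1,a^*T_Y(-2))=0$ for $a\in A$, the map $A\to T_Y$, $a\mapsto a'(0)$, is smooth, and so is $e:A\to Y$.

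\begin{lem}\label{lem:lift}
Let $c:[t_0,t_1]\to Y$ be a path such that $c^{-1}(Y\setminus B)$ is dense. There are paths $a_1,\ldots,a_n:[0,1]\to A$ and a continuous non-decreasing surjection $\ell:[0,1]\to[t_0,t_1]$, equal to $t_1$ on $[1/2,1]$, such that
\begin{enumerate}
\item $e(a_j(t))=c(\ell(t))$ for all $j$ and $t$;
\item the derivatives at $0\in\PP^1$ of the maps $a_j(1)$ form a basis of $T_{c(t_1)}Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Subdivide the interval so that each piece maps into the domain of a local section of $A_0\to Y$. By density, we may assume that the interior subdivision points do not map to $B$. At these points, join the successive lifts by paths in the fibers. After reparametrization, this gives $\ell$ and a lift on $[0,1/2]$, which we use for all $j$. On $[1/2,1]$ we move inside $e^{-1}(c(t_1))\subset A$. The map $a\mapsto a'(0)$ is open on this fiber, so we can arrange (2).
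\end{proof}

\section{Families of spheres}\label{sec:spheres}
\subsection{Setup and statement}

\begin{thm}\label{thm:spheres}
Let $Y$ be a rationally connected variety and $K$ a finite complex. Let $u:K\times\PP^1\to Y$ be a continuous map that is constant on $K\times\{\infty\}$. Then
\[
u_*(w\times[\PP^1])\in\Cyl_{j+2}(Y)\qquad\text{for all }w\in H_j(K).
\]
\end{thm}

We may assume that $n=\dim Y\geq1$, and that $K$ is a connected compact smooth manifold with boundary. Keep the notation $A,B,e,\rho$ of Section \ref{sec:pre}, and fix a Hermitian metric on $Y$. Let $\square\subset\CC$ be the closed unit square $0\leq\re z,\im z\leq 1$. After a homotopy, we may assume that $u$ is smooth and has the following properties.
\begin{itemize}
\item[(U1)] There is a point $o\in Y\setminus B$ such that $u(q,z)=o$ for all $q$ and all $z$ outside a compact subset of the interior of $\square$.
\item[(U2)] No map $u(q,\cdot)$ sends a horizontal segment of positive length into $B$.
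\end{itemize}
To arrange (U2), stratify $B$ by submanifolds. If a segment maps into $B$, then a smaller segment maps into one stratum. The horizontal $l$-jet of $u$ then lies in a submanifold of codimension at least $l+1$. For $l>\dim K+1$, jet transversality excludes this after a small perturbation near $u^{-1}(B)$.

Choose a smooth complex linear surjection $\varpi:Y\times\CC^m\to T_Y$ with a smooth right inverse $\iota$. For small $\xi\in\CC^m$, put
\[
U(q,z,\xi)=\exp_{u(q,z)}(\varpi\xi),\qquad b(q,z,\xi)=\frac{\partial U}{\partial\bar z}(q,z,\xi)\in T_{U(q,z,\xi)}Y .
\]
The derivative is computed in holomorphic coordinates on $Y$. Let $J=J(q,z,\xi)$ be the derivative of $\exp_{u(q,z)}$ at $\varpi\xi$, and put $\sigma=\iota J^{-1}$. Then $\sigma$ is a right inverse of $\partial U/\partial\xi$. The maps $U,b,J,\sigma$ are holomorphic in $\xi$, and $b=0$ for $z\notin\square$.

\subsection{Choosing the teeth}
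For $(q_0,\zeta)\in K\times\square$, apply Lemma \ref{lem:lift} to the path
\[
t\mapsto u(q_0,t+i\im\zeta),\qquad -1\leq t\leq\re\zeta .
\]
This is possible by (U2). We obtain $n$ paths in $A$, and $\rho$ moves their members to nearby points of $Y$. By compactness of $K\times\square$ and a partition of unity, we find a number $\kappa>0$ and a finite set $\mc A$ of \emph{types}. Each type $\alpha\in\mc A$ comes with
\begin{itemize}
\item an open set $K_\alpha\subset K$, a point $\zeta_\alpha\in\square$ and a number $\eta_\alpha>0$;
\item one of the paths $a_\alpha:[0,1]\to A$ given by the lemma, with $e(a_\alpha(0))=o$, and its function $\ell_\alpha:[0,1]\to[-1,\re\zeta_\alpha]$;
\item a continuous function $\varphi_\alpha\geq0$ on $K\times\square$, with compact support contained in $K_\alpha\times\{|z-\zeta_\alpha|<\eta_\alpha/4\}$.
\end{itemize}
Write
\[
R_{\alpha,t}(x,w)=\rho(a_\alpha(t),x)(w),\qquad R_\alpha=R_{\alpha,1},\qquad V_\alpha(x)=\frac{\partial R_\alpha}{\partial w}(x,0).
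\]
Thus $R_{\alpha,t}$ is holomorphic in $x$ and $w\in\PP^1$, and $R_{\alpha,t}(x,0)=x$. The data are chosen so that the following hold.
\begin{itemize}
\item[(T1)] If $q\in K_\alpha$ and $|z-\ell_\alpha(t)-i\im\zeta_\alpha|<\eta_\alpha$, then $R_{\alpha,t}(x,\cdot)$ is defined for all $x$ within distance $\kappa$ of $u(q,z)$. In particular $R_{\alpha,0}(x,\cdot)$ is defined for $x$ within distance $\kappa$ of $o$.
\item[(T2)] For each $(q,z)\in K\times\square$, the vectors $V_\alpha(u(q,z))$ with $\varphi_\alpha(q,z)>0$ span $T_{u(q,z)}Y$.
\end{itemize}
For small $\tau\in\CC$, the map $x\mapsto R_\alpha(x,\tau)$ is close to the identity, so it is invertible on a slightly smaller domain. We define holomorphic vector fields $V_\alpha(\cdot,\tau)$, with $V_\alpha(\cdot,0)=V_\alpha$, by
\begin{equation}\label{eq:V}
V_\alpha(R_\alpha(x,\tau),\tau)=\frac{\partial R_\alpha}{\partial w}(x,\tau).
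\end{equation}

Put $\mu=|\mc A|$ and $\theta=\pi/(4\mu)^2$. There are continuous functions $c_\alpha(q,z,\xi)$, defined for $z\in\square$ and small $\xi$, holomorphic in $\xi$ and vanishing where $\varphi_\alpha$ does, such that
\begin{equation}\label{eq:coeff}
\theta\sum_\alpha c_\alpha(q,z,\xi)\,V_\alpha(U(q,z,\xi))=b(q,z,\xi).
\end{equation}
Indeed, let $\Phi_\xi:\CC^{\mc A}\to T_{u(q,z)}Y$ send $(y_\alpha)$ to $J^{-1}\sum\varphi_\alpha y_\alpha V_\alpha(U)$. By (T2), $\Phi_0$ is surjective, so $\Phi_\xi\Phi_0^*$ is invertible for small $\xi$. We can take
\[
c_\alpha=\theta^{-1}\varphi_\alpha\cdot\big(\Phi_0^*(\Phi_\xi\Phi_0^*)^{-1}J^{-1}b\big)_\alpha .
\]
Fix $r_0>0$ such that all these functions are defined for $|\xi|\leq2r_0$, and such that $U(q,z,\xi)$ is then within distance $\kappa/2$ of $u(q,z)$.

\subsection{Placing the teeth}
Let $\delta<\min_\alpha\eta_\alpha/4$ be the inverse of a large integer, and divide $\square$ into squares of side $\delta$. In each square, place $\mu$ disjoint closed discs of radius $r=\delta/(4\mu)$, one for each type. Their centers lie on the horizontal midline, at distances $(2l-1)\delta/(2\mu)$ from the left edge, for $1\leq l\leq\mu$. Each disc occupies the fraction $\theta$ of its square.

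Discard a disc of type $\alpha$ if its center is at distance at least $\eta_\alpha/4$ from $\zeta_\alpha$. Call the remaining discs $D_1,\ldots,D_N$, and let $p_\nu$ be the center of $D_\nu$. When an index $\nu$ is given, $\alpha$ denotes the type of $D_\nu$.

Let $L_\nu$ be the arc that starts at $p_\nu$, goes up by a distance in the interval $(r,\delta/2)$, and then runs left to the line $\re z=-1$. In each row of squares, choose these distances to increase strictly with $\re p_\nu$. Then the arcs are pairwise disjoint, and $L_\nu$ meets no disc other than $D_\nu$.

There is a path $\lambda_\nu:[0,1]\to L_\nu$ with $\re\lambda_\nu(0)=-1$ and $\lambda_\nu(1)=p_\nu$, such that
\begin{equation}\label{eq:close}
|\lambda_\nu(t)-\ell_\alpha(t)-i\im\zeta_\alpha|<\eta_\alpha\qquad\text{for all }t.
\end{equation}
For $t\leq1/2$, take the point of the horizontal part of $L_\nu$ with real part $\min(\ell_\alpha(t),\re p_\nu)$. For $t\geq1/2$, run through the rest of the arc.

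Choose continuous functions $\psi_\alpha:K\to[0,1]$, with support in $K_\alpha$, such that $\psi_\alpha(q)=1$ whenever $\varphi_\alpha(q,\cdot)$ is not identically zero. Set
\[
t_\nu(q)=\psi_\alpha(q),\qquad z_\nu(q)=\lambda_\nu(t_\nu(q)).
\]
The points $z_\nu(q)$ are distinct. They will be the points of attachment of the teeth.

\subsection{Solving the Cauchy--Riemann equation}
Let $E$ be the H\"older space $C^{1/2}(\square,\CC^m)$, with a norm that dominates the supremum norm. For $\xi\in E$ with $\|\xi\|<r_0$, put
\[
c_\nu=c_\alpha(q,p_\nu,\xi(p_\nu)),\qquad \tau_\nu(z)=c_\nu\,\overline{(z-p_\nu)}\quad(z\in D_\nu).
\]
The $c_\nu$ are bounded independently of $\delta$, so $\tau_\nu=O(\delta)$. Also, $c_\nu=0$ unless $t_\nu(q)=1$. For small $\delta$, define $G_\delta(q,\xi)\in L^\infty(\square,\CC^m)$ by
\[
G_\delta(q,\xi)=\sigma\Big(\sum_\nu 1_{D_\nu}\,c_\nu\,V_\alpha(U,\tau_\nu)-b\Big).
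\]
Here $\sigma,U,b$ are evaluated at $(q,z,\xi(z))$, and terms with $c_\nu=0$ are omitted. This map is continuous in $(q,\xi)$, holomorphic in $\xi$, and bounded independently of $\delta$.

For $h\in L^\infty(\square,\CC^m)$, let
\[
\mc Th(z)=\frac1\pi\int_\square\frac{h(\zeta)}{z-\zeta}\,d\mathrm{Area}(\zeta)
\]
be its Cauchy transform. It satisfies $\partial_{\bar z}\mc Th=h$, is holomorphic outside $\square$, and vanishes at $\infty$. The operator $\mc T$ is bounded from $L^\infty$ to $W^{1,8}_{\mathrm{loc}}$, hence to $C^{3/4}(\square)$.

\begin{lem}\label{lem:small}
As $\delta\to0$, the norm $\|\mc TG_\delta(q,\xi)\|$ tends to $0$, uniformly for $q\in K$ and $\|\xi\|<r_0$.
\end{lem}
\begin{proof}
Put $h_\alpha=\theta c_\alpha\,\sigma V_\alpha(U)$, evaluated at $(q,z,\xi(z))$. As $q$ and $\xi$ vary, these functions of $z$ are uniformly bounded and equicontinuous. By \eqref{eq:coeff}, their sum is $\sigma b$. Let $\chi_\alpha$ be the characteristic function of the union of all discs of type $\alpha$, including the discarded ones. Since $c_\alpha$ vanishes at the center of a discarded disc and $\tau_\nu=O(\delta)$, we have
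\[
G_\delta(q,\xi)=\sum_\alpha(\theta^{-1}\chi_\alpha-1)h_\alpha+o(1),
\]
uniformly in the supremum norm. The function $\theta^{-1}\chi_\alpha-1$ has mean zero on every small square. So along any sequence $(\delta,q,\xi)$ with $\delta\to0$, the functions $G_\delta(q,\xi)$ tend to zero in the weak-$*$ topology of $L^\infty$. Their Cauchy transforms tend to zero pointwise and are bounded in $C^{3/4}$. Hence they tend to zero in $C^{1/2}$.
\end{proof}

Fix $\delta$ so that the norm in Lemma \ref{lem:small} is at most $r_0/8$. By the Cauchy estimates, $\xi\mapsto\mc TG_\delta(q,\xi)$ has Lipschitz constant at most $1/4$ on the ball $\|\xi\|\leq r_0/2$. So for $\xi^0\in E$ with $\|\xi^0\|<r_0/4$, the equation
\begin{equation}\label{eq:fixed}
\xi=\xi^0+\mc TG_\delta(q,\xi)
\end{equation}
has a unique solution in this ball. It is continuous in $q$ and holomorphic in $\xi^0$.

Take $\xi^0=0$, and extend the solution $\xi_q$ to $\PP^1$ by the right side of \eqref{eq:fixed}. By the maximum principle, $|\xi_q|\leq r_0/2$ everywhere. Put $g(z)=g_q(z)=U(q,z,\xi_q(z))$. The family $(g_q)$ is homotopic to $u$, by scaling $\xi_q$. The chain rule gives
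\begin{equation}\label{eq:g}
\frac{\partial g}{\partial\bar z}=\sum_\nu 1_{D_\nu}\,c_\nu\,V_\alpha(g,\tau_\nu).
\end{equation}
If $t_\nu(q)=1$, define $g_\nu:D_\nu\to Y$ by $g=R_\alpha(g_\nu,\tau_\nu)$. Since $\partial\tau_\nu/\partial\bar z=c_\nu$, equations \eqref{eq:V} and \eqref{eq:g} show that $g_\nu$ is holomorphic in the interior of $D_\nu$.

Set $\epsilon_\nu(q)=r^2c_\nu$, and let $C_q$ be the fiber of $\mc C$ over $(z_\nu(q),\epsilon_\nu(q))_\nu\in S$. Define $F_q:C_q\to Y$ by
\begin{equation}\label{eq:F}
F_q=\begin{cases}
R_\alpha(g_\nu(z),w_\nu)&\text{over }D_\nu,\text{ if }t_\nu(q)=1,\\
R_{\alpha,t_\nu(q)}(g(z_\nu(q)),w_\nu)&\text{on the tooth }\{z=z_\nu(q)\},\text{ if }t_\nu(q)<1,\\
g(z)&\text{elsewhere.}
\end{cases}
\end{equation}
These expressions are defined by (T1) and \eqref{eq:close}. In the second line we have $\epsilon_\nu(q)=0$, and $z_\nu(q)$ lies in no disc other than $D_\nu$. In the first line we have $z_\nu(q)=p_\nu$, and over the boundary of $D_\nu$,
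\[
w_\nu=\frac{r^2c_\nu}{z-p_\nu}=\tau_\nu(z).
\]
So the formulas agree there. Thus $F_q$ is continuous. By \eqref{eq:g} it is holomorphic away from finitely many circles, hence holomorphic everywhere.

The maps $F_q$ form a continuous family $F$. Indeed, for each $\nu$ the space $K$ is the union of the closed sets $\{t_\nu=1\}$ and $\{c_\nu=0\}$. The first line of \eqref{eq:F} is continuous over the first set. The other two lines are continuous over the second set. The two descriptions agree over the intersection.

\subsection{Proof of Theorem \ref{thm:spheres}}

\begin{lem}\label{lem:unobstructed}
Each $F_q$ is a smooth point of $\mc M$.
\end{lem}
\begin{proof}
Write $f=F_q$ and $C=C_q$, and let $s\in S$ be the point under $C$. Let
\[
\mathrm{ob}:T_sS\to H^1(C,f^*T_Y)
\]
send a first order deformation of $C$ to the obstruction to extending $f$ over it. The tangent space of $\mc M$ at $f$ has dimension $h^0(f^*T_Y)+\dim\ker(\mathrm{ob})$. On the other hand, $\dim_f\mc M\geq\chi(f^*T_Y)+\dim S$ by \cite[Theorem II.1.7]{Kol}. So it suffices to show that $\mathrm{ob}$ is surjective.

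Let $\infty$ be the point $z=\infty$ of the handle. The teeth of $C$ are very free, so $H^1(C,f^*T_Y(l\infty))=0$ for large $l$. Hence every class in $H^1(C,f^*T_Y)$ is the coboundary of a principal part at $\infty$.

Let $P$ be a polynomial in $z$ with values in $\CC^m$, and solve \eqref{eq:fixed} with $\xi^0=tP$ for small $t\in\CC$. The right side of \eqref{eq:fixed} extends the solution to $\CC$. On any bounded set, the extension is smaller than $r_0$ once $t$ is small enough. Formula \eqref{eq:F} now gives holomorphic maps over this bounded set, defined on the fibers over $(z_\nu(q),\epsilon_\nu(t))_\nu$. These maps and the numbers $\epsilon_\nu(t)$ are holomorphic in $t$.

Differentiating at $t=0$, we obtain a vector $v\in T_sS$ and an extension of $f|_{C\setminus\{\infty\}}$ over the corresponding first order deformation. Near $\infty$, where $\mc C$ is a product, this extension is the meromorphic vector field
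\[
\frac{\partial U}{\partial\xi}(q,z,\xi_q(z))\cdot\big(P(z)+O(1/z)\big).
\]
Thus $\mathrm{ob}(v)$ is, up to sign, the coboundary of its principal part. By (U1), the map $\partial U/\partial\xi:\mc O^m\to f^*T_Y$ is a holomorphic surjection near $\infty$. So every principal part arises from some $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
By Lemmas \ref{lem:smoothlocus} and \ref{lem:unobstructed}, the pair $(F,w)$ sweeps a class $\beta\in\Cyl_{j+2}(Y)$.

We compute $\beta$ by a homotopy. For $t\in[0,1]$, replace $\epsilon_\nu$ by $t\epsilon_\nu$, and replace the first line of \eqref{eq:F} by
\[
R_\alpha\big(g_\nu(z),\,w_\nu+(1-t)\tau_\nu(z)\big).
\]
Over the boundary of $D_\nu$ we now have $w_\nu=t\tau_\nu$, so this is a homotopy of continuous families. At $t=0$ every fiber has $N$ teeth. The map on the handle is $g_q$, and the map on the $\nu$-th tooth is
\[
\rho\big(a_\alpha(t_\nu(q)),g_q(z_\nu(q))\big)\in A .
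\]
Integration along the fibers is then the sum of the integrals over the components. Therefore
\[
\beta=u_*(w\times[\PP^1])+\sum_\nu\beta_\nu,
\]
where $\beta_\nu$ is the image of $w\times[\PP^1]$ under the family of $\nu$-th teeth. This family is induced by a continuous map from $K$ to the smooth quasi-projective variety $A$. Compactifying $A$ as in the proof of Lemma \ref{lem:smoothlocus}, we get $\beta_\nu\in\Cyl_{j+2}(Y)$. The theorem follows.
\end{proof}

\section{Hilbert schemes and complex bordism}\label{sec:hilb}
\subsection{Setup and statement}

\begin{thm}\label{thm:hilb}
Let $X$ be a rationally connected variety of dimension $d$. Let $P$ be a connected finite complex, and let $\gamma:P_+\to\MU\wedge X_+$ be a stable map. There are a rationally connected variety $Y$, a cycle $Z\in\CH^d(Y\times X)$ and a continuous map $u:P\to Y$ such that
\[
\gamma_*=Z_*\circ u_*:H_k(P)\to H_k(X)\qquad\text{for all }k>0 .
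\]
\end{thm}

For $N\geq1$ and $M\geq2$, let $\mc H_{N,M}$ be the scheme of pairs consisting of a local complete intersection $T\subset\AAA^M$ of length $N$ and a morphism $T\to X$. It is open in the Hilbert scheme of $\AAA^M\times X$.

\begin{lem}\label{lem:hilb}
The scheme $\mc H_{N,M}$ is a smooth, simply connected, quasi-projective variety. Its smooth projective compactifications are rationally connected.
\end{lem}
\begin{proof}
Finite local complete intersections in $\AAA^M$ are unobstructed and smoothable. Morphisms from a finite scheme to the smooth variety $X$ are unobstructed. So $\mc H_{N,M}$ is smooth, and the locus where $T$ is reduced is dense. This locus is the free quotient of $\mathrm{Conf}_N(\AAA^M)\times X^N$ by the symmetric group $\mathfrak S_N$, where $\mathrm{Conf}_N$ is the ordered configuration space. This proves irreducibility and the last assertion.

The fundamental group of the reduced locus is $\mathfrak S_N$, and it surjects onto $\pi_1(\mc H_{N,M})$. Consider the subschemes $\{x_1^2=t,\ x_2=\cdots=x_M=0\}$ for $|t|\leq1$, together with $N-2$ fixed distant points and a constant map to $X$. The boundary of this disc is a transposition. Since a transposition normally generates $\mathfrak S_N$, we get $\pi_1(\mc H_{N,M})=1$.
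\end{proof}

\subsection{Complex realization of an infinite loop space}
Let $\mathrm{SH}^{S^1}$ and $\mathrm{SH}$ be the stable $\infty$-categories of motivic $S^1$-spectra and $\PP^1$-spectra over $\CC$, with the adjunction
\[
\sigma^\infty:\mathrm{SH}^{S^1}\rightleftarrows\mathrm{SH}:\omega^\infty .
\]
The functor $\omega^\infty$ preserves colimits, because $\sigma^\infty$ sends compact generators to compact objects. We write $\MGL$ and $\MZ$ for the motivic spectra of algebraic cobordism and of motivic cohomology.

Sending a smooth variety to its space of complex points extends to realization functors on presheaves of spaces, on $\mathrm{SH}^{S^1}$ and on $\mathrm{SH}$. We denote all three by $|\cdot|$. They preserve colimits and invert motivic equivalences. The first preserves finite products, and the other two preserve smash products. We have $|\MGL|=\MU$ and $|\MZ|=\HZ$. The counit of the adjunction gives a natural map
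\[
\phi_E:|\omega^\infty E|\to|E|,\qquad E\in\mathrm{SH}.
\]
We use the following results.
\begin{itemize}
\item[(M1)] For a smooth variety $V$, the $S^1$-spectrum $\omega^\infty(\MZ\wedge V_+)$ is the motivic localization of the Eilenberg--Mac Lane spectrum of the presheaf $\ZZ_{\mathrm{tr}}(V)$ of finite correspondences. This follows from \cite{RO} and the cancellation theorem \cite{Voe}.
\item[(M2)] We have $\MZ\simeq\MGL/(a_1,a_2,\ldots)$, where the $a_n$, of bidegree $(2n,n)$, are generators of the Lazard ring (Hopkins--Morel; see \cite{Hoy}).
\item[(M3)] For the homotopy $t$-structures, $\MGL$ is connective and $\omega^\infty$ preserves connective objects. The connective $S^1$-spectra are generated under colimits and extensions by smooth varieties \cite{Mor,Hoy}. In particular their realizations are connective.
\end{itemize}

The next lemma may be known to experts.

\begin{lem}\label{lem:realization}
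For a smooth variety $X$ and $E=\MGL\wedge X_+$, the map $\phi_E$ is an equivalence.
\end{lem}
\begin{proof}
Let $\mc D(E)$ be the cone of $\phi_E$. The functor $\mc D$ is exact and preserves colimits.

\emph{1. Motivic cohomology.} We show that $\mc D(\MZ\wedge V_+)=0$ for every smooth variety $V$. Let $\ZZ[V]$ be the free abelian presheaf on $V$. By (M1), we have maps
\[
\HZ\wedge V(\CC)_+=|\ZZ[V]|\to|\ZZ_{\mathrm{tr}}(V)|\xrightarrow{\phi}\HZ\wedge V(\CC)_+ .
\]
The composite is obtained by smashing $V(\CC)_+$ with a unit preserving map $\HZ\to\HZ$, so it is an equivalence. It suffices to show that $|\mc G|=0$, where $\mc G$ is the kernel or the cokernel of $\ZZ[V]\to\ZZ_{\mathrm{tr}}(V)$.

A section of the kernel vanishes on each connected component. A finite correspondence becomes a linear combination of graphs after pull-back along a proper surjection from a smooth variety. So $\mc G$ has zero sheafification in the $h$-topology. By resolution of singularities, the smooth varieties form a basis of this topology. For any abelian group $\Lambda$, the presheaf $V'\mapsto R\Gamma(V'(\CC),\Lambda)$ satisfies descent for open covers and for proper surjections \cite[\S5.3]{Del}, and has no negative cohomology. It is therefore an $h$-hypersheaf, and receives no non-zero map from any shift of $\mc G$. By adjunction, $H^*(|\mc G|,\Lambda)=0$ for all $\Lambda$. Since $|\mc G|$ is connective, it is zero.

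The spectrum $\Sigma^{2n,n}\MZ\wedge X_+$ is a retract of $\MZ\wedge(X\times(\PP^1)^n)_+$ for $n\geq0$, so $\mc D$ vanishes on it too.

\emph{2. Algebraic cobordism.} Put $E_n=\Sigma^{2n,n}\MGL\wedge X_+$ for $n\geq0$. By (M3), $\mc D(E_n)$ is $n$-connective. Suppose that $\mc D(E_n)$ is $(n+l)$-connective for all $n$. By (M2), the fiber of $E_n\to\Sigma^{2n,n}\MZ\wedge X_+$ is built, by colimits and extensions, from non-negative suspensions of the $E_{n'}$ with $n'>n$. By the first step, $\mc D$ takes the same value on $E_n$ and on this fiber. Hence $\mc D(E_n)$ is $(n+l+1)$-connective. By induction on $l$, we get $\mc D(E_0)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hilb}}
For a smooth variety $V$, let $\mc F(V)$ be the groupoid of finite flat local complete intersection morphisms $T\to V$ together with a morphism $T\to X$. Disjoint union makes $\mc F$ a presheaf of commutative monoids. Let $\mc F_N$ be its part of degree $N$. We need the following theorem.

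\begin{thm}[{\cite[\S\S3.3--3.4]{EHKSY}}]\label{thm:EHKSY}
For a smooth variety $X$, there is an equivalence of presheaves of commutative monoids
\[
\Omega^\infty\omega^\infty(\MGL\wedge X_+)\simeq L_{\mathrm{zar}}(L_{\AAA^1}\mc F)^{\mathrm{gp}} .
\]
\end{thm}

Here $L_{\mathrm{zar}}$ is Zariski sheafification, $L_{\AAA^1}$ is the $\AAA^1$-localization of presheaves, and $\mathrm{gp}$ denotes group completion. For $X$ a point, the passage from this theorem to Hilbert schemes is carried out motivically in \cite{EHKSY,BEHKSY}.

\begin{proof}[Proof of Theorem \ref{thm:hilb}]
\emph{1. Group completion.} By (M3) and Theorem \ref{thm:EHKSY}, the $S^1$-spectrum $\omega^\infty(\MGL\wedge X_+)$ is the motivic localization of the connective spectrum associated with $\mc F$. Realization preserves colimits and finite products, so it commutes with the bar constructions that define this spectrum. Lemma \ref{lem:realization} therefore gives
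\begin{equation}\label{eq:gp}
\Big(\coprod_N|\mc F_N|\Big)^{\mathrm{gp}}\simeq\Omega^\infty(\MU\wedge X_+).
\end{equation}
A point of $\mc F(V)$ defines a morphism $V_+\to\MGL\wedge X_+$ in $\mathrm{SH}$. Its realization is adjoint to the map $V(\CC)\to\Omega^\infty(\MU\wedge X_+)$ given by \eqref{eq:gp}.

\emph{2. Approximation by Hilbert schemes.} We claim that the forgetful maps give an equivalence $\operatorname{colim}_M\mc H_{N,M}(\CC)\simeq|\mc F_N|$. Every presheaf is a colimit of representable ones, and colimits of presheaves are universal. So we may check this after base change along a point $T\to V$ of $\mc F_N$. The base change of $\mc H_{N,M}$ is the scheme of closed $V$-embeddings $T\to\AAA^M_V$. It is open in the vector bundle $\mc O_T^{\oplus M}$ over $V$, and it contains the $M$-tuples that span the fiber of $\mc O_T$. Its complement thus has codimension at least $M-N+1$, and the claim follows.

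By Lemma \ref{lem:hilb}, each $|\mc F_N|$ is connected and simply connected. Stabilize by adding a fixed point of $\mc F_1$. By the group completion theorem \cite{MS}, the map from $\operatorname{colim}_N|\mc F_N|$ to the base component of $\Omega^\infty(\MU\wedge X_+)$ is a homology equivalence. The source is simply connected. The target is an $H$-space with $H_1=0$, so it is simply connected too. Hence the map is a weak equivalence.

\emph{3. Conclusion.} Since $P$ is connected and finite, we obtain $N$, $M$ and a map $u:P\to\mc H_{N,M}(\CC)$ with the following property. Let
\[
\psi:(\mc H_{N,M})_+\to\MGL\wedge X_+
\]
be the morphism defined by the universal family. Then the adjoints of $\gamma$ and of $|\psi|\circ u$ are homotopic, up to translation by a point of $\Omega^\infty(\MU\wedge X_+)$. This translation does not affect the induced maps on homology in positive degrees. So $\gamma_*=|\psi|_*\circ u_*$ in these degrees.

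Compose $\psi$ with $\MGL\to\MZ$. Since $X$ is smooth and projective, duality identifies the result with a cycle $Z^0\in\CH^d(\mc H_{N,M}\times X)$, and $|\psi|_*$ is the action of its cycle class. Let $Y$ be a smooth projective compactification of $\mc H_{N,M}$, and let $Z$ be the closure of $Z^0$. By Lemma \ref{lem:hilb}, the variety $Y$ is rationally connected.
\end{proof}

\section{Proof of main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
One inclusion is Lemma \ref{lem:basic}(1). For the other, let $\gamma:K_+\wedge S^2\to\MU\wedge X_+$ be a stable map, and let $w\in H_{k-2}(K)$. The finite complex
\[
P=K_+\wedge S^2=(K\times\PP^1)/(K\times\{\infty\})
\]
is connected. Apply Theorem \ref{thm:hilb} to the composite of $\gamma$ with $P_+\to P$. We obtain a rationally connected variety $Y$, a cycle $Z$, and a map $u:K\times\PP^1\to Y$ that is constant on $K\times\{\infty\}$, with
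\[
\gamma_*w=Z_*\,u_*(w\times[\PP^1]).
\]
This class lies in $\Cyl_k(X)$ by Theorem \ref{thm:spheres} and Lemma \ref{lem:basic}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (1) follows from Theorem \ref{thm:main} and Lemma \ref{lem:basic}(3).

For (2), it suffices to show that $\MU_k(X)\to H_k(X)$ is surjective after localization at $p$. We may replace $\MU$ by its $p$-local summand $\mathrm{BP}$, whose homotopy groups are free $\ZZ_{(p)}$-modules in degrees divisible by $2p-2$. All differentials in the Atiyah--Hirzebruch spectral sequence have torsion image. By hypothesis, the columns $j\leq k-2p+1$ of the $E^2$-page are torsion free. By induction on the page, they receive no non-zero differential and remain torsion free. Every differential that leaves $H_k(X,\ZZ_{(p)})$ and can be non-zero lands in one of these columns. So all of them vanish.

For (3), Theorem \ref{thm:main} and Lemma \ref{lem:basic}(3) identify $I_k(X)$ with the cokernel of $\MU_k(X)\to H_k(X)$ for $k\leq 6$. The column $j=0$ of the spectral sequence splits off, and the column $j=1$ is zero. So $d_3$ is the only differential on $H_k(X)$ that can be non-zero, and it vanishes for $k\leq4$.
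\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coniveau}]
By Corollary \ref{cor:main}(2), we have $H_k(X)=\Cyl_k(X)$. We conclude as in \cite[Lemma 1.2]{Voi}. Given $(W,\Gamma)$, take a product with a projective space or cut by general ample divisors, so that $\dim W=k-2$. By the Lefschetz hyperplane theorem, this does not decrease the image of $H_{k-2}(W)$. The cylinder homomorphism then factors through the homology of resolutions of the components of $\Gamma$, which have dimension $k-1$.

A smooth Fano variety is rationally connected. A smooth complete intersection of ample divisors in a rational homogeneous space has torsion free homology, by the Lefschetz theorem and Poincar\'e duality. The last assertions follow from Corollary \ref{cor:main}(2) and the case $k=d$.
\end{proof}

\section{Examples}\label{sec:examples}
Fix a prime $p$, and identify $\mu_p$ with $\ZZ/p$. The Milnor operation $Q_i$ on mod $p$ cohomology is a derivation of degree $2p^i-1$, and $Q_0$ is the Bockstein. Each $Q_i$ kills the Chern classes and the Thom classes of complex vector bundles. It therefore commutes with Gysin maps between compact complex manifolds.

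\begin{lem}\label{lem:milnor}
Let $X$ be a smooth projective variety, let $y\in H^2(X,\ZZ/p)$, and put $k=2p^i+1$. Then $Q_iy$ vanishes on $\Cyl_k(X)$. If $Q_0Q_iy\neq0$, then $Q_iy$ defines a surjection $I_k(X)\to\ZZ/p$.
\end{lem}
\begin{proof}
With the notation of the proof of Lemma \ref{lem:basic}(1), we have
\[
\langle Q_iy,\Gamma_*w\rangle=\langle\pi_*f^*Q_iy,w\rangle=\langle Q_i(\pi_*f^*y),w\rangle=0,
\]
because $\pi_*f^*y$ has degree $0$. If $Q_iy$ vanishes on all of $H_k(X)$, then its image in $H^k(X,\QQ/\ZZ)=\mathrm{Hom}(H_k(X),\QQ/\ZZ)$ is zero. The Bockstein factors through this group, so $Q_0Q_iy=0$.
\end{proof}

We start with a Brauer class on a Godeaux--Serre variety. We then use Severi--Brauer fibrations to remove ramification, as Colliot-Th\'el\`ene and Ojanguren do with quadrics \cite{CTO}.

\begin{proof}[Proof of Theorem \ref{thm:example}]
\emph{1. A Godeaux--Serre variety.} Let $m=2p^i+2$ and $M>m$. Let $G=\mu_p\times\mu_p$ act on $\PP=\PP(\CC^M\oplus\CC^M\oplus\CC^M)$, trivially on the first block and by the two coordinate characters on the others. Put $B=\PP/G$. Let $D\subset B$ be the image of the locus where one of the blocks vanishes. It has codimension $M$, and $\PP\to B$ is a $G$-torsor over $B^0=B\setminus D$.

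Let $x_1,x_2\in H^1(B^0,\ZZ/p)$ be the classes of this torsor. Choose a coordinate $s_j$ in the $j$-th block, for $j=0,1,2$. At the generic point, $x_1$ and $x_2$ are the Kummer classes of $f=(s_1/s_0)^p$ and $g=(s_2/s_0)^p$. So $x_1x_2$ has Brauer class $b=(f,g)\in\Br(B^0)$.

A general complete intersection $Z\subset B$ of very ample divisors, of dimension $m$, is smooth and disjoint from $D$. The functions $f$ and $g$ are units at its generic point $\eta$. The map $H^m(BG,\ZZ/p)\to H^m_G(\PP,\ZZ/p)$ is injective, because $G$ has a fixed point. The map $H^m_G(\PP,\ZZ/p)\to H^m(Z,\ZZ/p)$ is injective by the Lefschetz theorem for the preimage of $Z$ in $\PP$. With $v_j=Q_0x_j$, we conclude that
\begin{equation}\label{eq:nonzero}
Q_0Q_i(x_1x_2)|_Z=\pm\big(v_1^{p^i}v_2-v_1v_2^{p^i}\big)\big|_Z\neq0 .
\end{equation}

\emph{2. Construction of $X$.} Let $x\in D$ be a closed point. In the semilocal ring of $B$ at $\{x,\eta\}$, the ideals of $D$ and $Z$ are comaximal. So there is a rational function that is regular at $x$ and at $\eta$, equals $1$ on $D$ near $x$, and takes the value $g(\eta)^{-1}$ at $\eta$. By quasi-compactness, we find finitely many such functions $h_1,\ldots,h_l$ such that at each point of $D$, some $h_j$ is regular with value $1$.

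The cyclic algebras $(f,gh_j)$ of degree $p$ are Azumaya algebras on a neighbourhood $B'\subset B^0$ of $\eta$, and they split at $\eta$. Let $X^0\to B'$ be the fiber product of their Severi--Brauer schemes, and let $X$ be a smooth projective compactification of $X^0$. All these algebras split over $\CC(\PP)$, where $f$ is a $p$-th power. So $X$ is unirational.

\emph{3. The class $b$ is unramified on $X$.} In $\Br(\CC(X))$ we have $b=-(f,h_j)$ for every $j$. Consider a divisorial valuation of $\CC(X)$. If its center on $B$ lies in $B^0$, then $b$ is unramified at it. Otherwise the center lies in $D$, and some $h_j$ is a unit with residue $1$. Then $h_j$ is a $p$-th power in the completion, and $b$ is again unramified. By purity, $b\in\Br(X)[p]$. Choose a lift $y\in H^2(X,\ZZ/p)$ of $b$.

\emph{4. Non-vanishing.} The fiber of $X^0$ over $\eta$ has a rational point. So there are a smooth projective variety $Z'$, a birational morphism $Z'\to Z$, and a morphism $Z'\to X$ that generically lifts the inclusion $Z\subset B$. The pull-backs of $y$ and of $x_1x_2$ to $Z'$ have the same Brauer class. They therefore differ by the first Chern class of a line bundle, which is killed by $Q_i$. Since $H^*(Z,\ZZ/p)\to H^*(Z',\ZZ/p)$ is injective, \eqref{eq:nonzero} gives $Q_0Q_iy\neq0$. Now apply Lemma \ref{lem:milnor}.
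\end{proof}

\begin{rem}
For $p=2$ we have $Q_0Q_1y=(Q_0y)^2$. So in degree $5$, the hypothesis of Lemma \ref{lem:milnor} is the condition used in \cite{BO,OR} to obstruct strong coniveau on $H^3$.
\end{rem}

\begin{rem}
In general $\Cyl_k$ is larger than the image of $\MU_k$. Take $X$ and $y$ as above, and $\beta\in H_{2p^i+1}(X)$ with $\langle Q_iy,\beta\rangle\neq0$. The class $\beta\times[\PP^1]$ on $X\times\PP^1$ is a cylinder class. It pairs non-trivially with $Q_i(y\times h)$, where $h$ generates $H^2(\PP^1,\ZZ/p)$. So it is not represented by a stably complex manifold.
\end{rem}

\section{Questions and expectations}\label{sec:questions}
\subsection{Strong coniveau in the presence of torsion}
A class may have large strong coniveau without being a cylinder class. Thus Theorem \ref{thm:main} does not decide whether the hypothesis on torsion in Theorem \ref{thm:coniveau} is needed, and we do not settle the following.

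\begin{ques}
Does the middle cohomology of every rationally connected variety of positive dimension have strong coniveau at least $1$?
\end{ques}

The first case that our results leave open is that of a fivefold for which $d_3:H_5(X)\to H_2(X)$ is non-zero. Such a variety has $2$-torsion in its Brauer group.

\subsection{Positive characteristic}
The proof of Theorem \ref{thm:spheres} is analytic. The results of Tian and Xu in degrees $2$ and $3$ \cite{TX} suggest that there should be an algebraic counterpart.

\begin{ques}
Let $X$ be a smooth projective separably rationally connected variety over an algebraically closed field, and let $\ell$ be an invertible prime. Is the subgroup of the $\ell$-adic homology generated by cylinders over smooth projective bases determined by the \'etale homotopy type of $X$, as in Theorem \ref{thm:main}?
\end{ques}

\end{document}
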